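\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[Hilbert's thirteenth problem for elliptic polylogarithms]
{Hilbert's Thirteenth Problem for\\ Elliptic Polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
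We prove that a multiple elliptic polylogarithm of depth $r\geq 2$ cannot be obtained from holomorphic functions of $r-1$ variables by composition, algebraic operations and the solution of implicit equations. In particular, the depth reduction theorem for multiple polylogarithms has no analogue in genus one. The proof rests on a general obstruction to superposition, which is built from the $p$-curvature at an infinite prime and can be non-zero for functions solvable by quadratures. It also shows that the distribution function of a general Gaussian vector in $\R^n$ is not a superposition of functions of fewer than $n$ variables.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Hilbert's thirteenth problem \cite{Hi} asks whether a given function can be written as a superposition of functions of fewer variables. By the theorems of Kolmogorov and Arnold, this is always possible with continuous functions. With holomorphic functions it is impossible in general, as Hilbert saw by counting Taylor coefficients, but that argument does not decide any particular case. Ostrowski \cite{Os} showed that
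$$\sum_{m\geq 1}\frac{x^m}{m^{y}}$$
is not a superposition of holomorphic functions of one variable and algebraic functions, because it satisfies no algebraic differential equation.

This method is useless for iterated integrals, which are defined by differential equations. They are nonetheless a class of functions for which the question matters in practice. Many of them do reduce to fewer variables, through identities which are far from obvious, and these identities are used both in the study of special values of zeta functions and in the evaluation of Feynman integrals.

In this paper we solve the problem for multiple elliptic polylogarithms. The functions which may enter a superposition are arbitrary: they need not be periods or satisfy any differential equation, they may be nested any number of times, and they may be inverted in several variables at once.

\subsection{The rational case}
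Consider the multiple logarithm
\begin{equation}\label{introrat}
\int_{c<t_1<\ldots<t_r<z}\frac{dt_1}{t_1-a_1}\cdots\frac{dt_r}{t_r-a_r}\ ,
\end{equation}
where the $t_i$ are ordered along a path from $c$ to $z$. For $r\leq 3$ it is a polynomial in logarithms, dilogarithms and trilogarithms of rational functions, so only functions of one variable are needed. For $r=4$ the classical polylogarithms of rational functions no longer suffice \cite{Wo}. Rudenko \cite{Ru} proved the general statement predicted by Goncharov's depth conjecture \cite{Go}: every multiple polylogarithm of weight $r\geq2$ can be expressed by those of depth at most $\lfloor r/2\rfloor$. Thus $(\ref{introrat})$ is a superposition of functions of $\lfloor r/2\rfloor$ variables and arithmetic operations.

\subsection{The elliptic case}
Let $\E=\C/(\Z+\tau\Z)$ be a fixed elliptic curve and let $\theta$ be its odd theta function. The role of $1/t$ is played by the coefficients of the Kronecker function
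\begin{equation}\label{kron}
F(t,\alpha)=\frac{\theta'(0)\,\theta(t+\alpha)}{\theta(t)\,\theta(\alpha)}=\sum_{m\geq0}g^{(m)}(t)\,\alpha^{m-1}\ ,
\end{equation}
of which the first two are $g^{(0)}=1$ and $g^{(1)}=\theta'/\theta$. For $n_1,\ldots,n_r\geq1$, the multiple elliptic polylogarithm of depth $r$ is
\begin{equation}\label{introgamma}
\Gamma_{n_1,\ldots,n_r}(c;a_1,\ldots,a_r;z)=\int_{c<t_1<\ldots<t_r<z}\ \prod_{i=1}^r g^{(n_i)}(t_i-a_i)\,dt_i\ .
\end{equation}
By translating, and by cutting the path in two, one reduces to the case where $a_r=0$ and $c$ is constant. This leaves $r$ variables.

Our main result (theorem \ref{main} and corollary \ref{maincor}) is that no further reduction is possible. \emph{For every $\E$, every $r\geq2$ and all $n_1,\ldots,n_r\geq1$, the function $(\ref{introgamma})$ is not a superposition of holomorphic functions of $r-1$ variables and algebraic functions, on any open set.} In particular it cannot be expressed by elliptic or ordinary multiple polylogarithms of lower depth. The analogue $\Gamma_{1,\ldots,1}$ of $(\ref{introrat})$ needs $r$ variables rather than $\lfloor r/2\rfloor$. The first case says that
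$$(a,z)\ \mapsto\ \int_c^z\log\theta(t-a)\ d\log\theta(t)$$
cannot be built from functions of one variable, although its rational counterpart is a sum of dilogarithms and products of logarithms.

To prove this, we construct a derivation which kills every superposition of functions of $k$ variables, and then evaluate it on $(\ref{introgamma})$. The construction starts in characteristic $p$. There, the $p$-th powers $\psi_i=\partial_i^p$ of the partial derivatives are again derivations, and a function killed by a vector field $D$ is also killed by $D^p$. It follows that on the functions of $k$ given arguments, any $k+1$ of the $\psi_i$ become linearly dependent, modulo vector fields, with coefficients which are $p$-th powers and hence \emph{constants}. We transport this structure to characteristic zero by an ultraproduct. It can then be combined with other derivations which commute with the $\partial_i$, such as logarithms of monodromy operators. Any Lie polynomial in all these derivations which is alternating in $k+1$ of the $\psi_i$ has the required property (theorem \ref{chain}).

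For $(\ref{introgamma})$, the evaluation takes place in the Lie algebra of the pure braid group of the torus. The feature of genus one which we exploit is that a small loop around a pole is already a commutator.

The obstruction is not confined to polylogarithms. As a second application, we show that the normal distribution function in $n$ variables, with a fixed general covariance matrix, is not a superposition of functions of $n-1$ variables (theorem \ref{gauss}).

\subsection{Plan of the paper}
In \S2 we define the superpositions we allow and prove a lemma on derivations. The general method occupies \S3, where we construct the $p$-curvature in characteristic zero, and \S4, where we derive the obstruction and apply it to the normal distribution.

The remaining sections concern the elliptic case. In \S5 we describe the action of our derivations on unipotent functions on the configuration space of $\E$. The computation with braids is in \S6, and the main theorem is proved in \S7.

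\subsection{Related work}
See \cite{Vi} for the history of Hilbert's problem and \cite{FW} for its algebraic version. We say nothing about the latter, since algebraic functions are free of charge here. Superpositions of holomorphic functions of one variable are the subject of Beloshapka's theory of analytic complexity \cite{Be}. In that setting, Sadykov \cite{Sa} computed the complexity of certain hypergeometric functions, and Stepanova \cite{St} showed that there are differentially algebraic functions of infinite complexity. The lower bounds for polylogarithms that we know of concern expressions through other polylogarithms with algebraic arguments (see \cite{Wo} and the introduction to \cite{Ch}). We know of no earlier one for $(\ref{introgamma})$ which excludes arbitrary functions of fewer variables, even for $r=2$.

Multiple elliptic polylogarithms were constructed by Brown and Levin \cite{BL}. We use the meromorphic version $(\ref{introgamma})$ of \cite{BDDT}. The idea of testing membership in a class of functions by derivations which satisfy the chain rule for that class is due to Ax \cite{Ax} and Wilkie \cite{Wi}. For the $p$-curvature see \cite{Ka}, and for ultraproducts of Frobenius maps see \cite{Hr}.

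\section{Preliminaries: superpositions and symmetries}

\subsection{Representable functions}
Let $x_1,\ldots,x_n$ be the coordinates on $\C^n$, and let $k\geq1$.

\begin{defn}\label{defrep}
A holomorphic function $f$ is \emph{$k$-representable} if, on some non-empty connected open subset $U$ of its domain, it belongs to a family of holomorphic functions $y_1,\ldots,y_m$ which satisfy equations
\begin{equation}\label{system}
R_1(x,y)=\ldots=R_m(x,y)=0\ ,\qquad \det\Big(\frac{\partial R_j}{\partial y_l}\Big)(x,y(x))\not\equiv0\ .
\end{equation}
Each $R_j$ is required to be either a polynomial, or of the form $v_0-g(v_1,\ldots,v_k)$, where $g$ is holomorphic and $v_0,\ldots,v_k$ are among the variables $x_i,y_l$.
\end{defn}

A finite superposition of holomorphic functions of at most $k$ variables and of algebraic functions of any number of variables is $k$-representable. Indeed, one takes the intermediate results for the $y_l$, and the Jacobian matrix is then triangular. General systems $(\ref{system})$ allow implicit functions as well.

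\subsection{Symmetries}\label{sectsym}
A differential ring is a commutative ring with $n$ commuting derivations $\partial_1,\ldots,\partial_n$. Let $L$ be a differential field of characteristic zero, with field of constants $\Cc$. We write $dy=\sum_i\partial_iy\;dx_i$, where the $dx_i$ are formal symbols, and call an $L$-linear combination of the $\partial_i$ a \emph{vector field}. Recall that a differential subfield of $L$ is linearly disjoint from $\Cc$ over its own constants.

\begin{defn}
A \emph{symmetry} of $L$ is a derivation of $L$ which kills $\Cc$ and commutes with every $\partial_i$.
\end{defn}

The symmetries form a Lie algebra over $\Cc$, in which the $\partial_i$ are central.

Let $u_1,\ldots,u_s\in L$ have linearly independent differentials. The `functions of $u_1,\ldots,u_s$' form a subfield
$$N=\{y\in L:\ dy=\textstyle\sum_l y_l\,du_l\ \hbox{ for some }y_1,\ldots,y_s\in L\}\ .$$
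A symmetry $\delta$ need not preserve $N$, since it moves the arguments $u_l$. We correct for this by setting
\begin{equation}\label{tilde}
\widetilde\delta y=\delta y-\sum_l y_l\,\delta u_l\qquad\hbox{for }y\in N\ .
\end{equation}

\begin{lem}\label{lemtilde}
The map $\delta\mapsto\widetilde\delta$ is a homomorphism of Lie algebras over $\Cc$ from the symmetries of $L$ to the $\Cc$-linear derivations of $N$.
\end{lem}

\begin{proof}
Let $y\in N$. From $\sum_l dy_l\wedge du_l=0$ we get $y_l\in N$ and $y_{lm}=y_{ml}$. Since $\delta$ commutes with $d$,
$$d(\widetilde\delta y)=\sum_l\delta y_l\;du_l-\sum_m\delta u_m\;dy_m=\sum_l\widetilde\delta(y_l)\,du_l\ .$$
Hence $\widetilde\delta y\in N$ and $(\widetilde\delta y)_l=\widetilde\delta(y_l)$. It is clear that $\widetilde\delta$ is a derivation which kills $\Cc$. If $\epsilon$ is a second symmetry, apply $\delta$ to $\epsilon y=\widetilde\epsilon y+\sum y_l\,\epsilon u_l$ to obtain
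$$\delta\epsilon y=\widetilde\delta\,\widetilde\epsilon y+\sum_l\big(\widetilde\epsilon(y_l)\,\delta u_l+\widetilde\delta(y_l)\,\epsilon u_l\big)+\sum_{l,m}y_{lm}\,\delta u_m\,\epsilon u_l+\sum_l y_l\,\delta\epsilon u_l\ .$$
The two middle sums are symmetric in $\delta,\epsilon$. Therefore $[\delta,\epsilon]y=[\widetilde\delta,\widetilde\epsilon\,]y+\sum y_l\,[\delta,\epsilon]u_l$.
\end{proof}

\section{The $p$-curvature in characteristic zero}

\subsection{An ultraproduct}
Call a set \emph{small} if its cardinality is at most that of $\C$. For each prime $p$, choose an existentially closed differential field $K_p$ of characteristic $p$. This means that a finite system of differential polynomial equations over $K_p$ has a solution in $K_p$ as soon as it has one in a differential field extension. Such fields are obtained as unions of chains of extensions.

Form a non-principal ultraproduct of the $K_p$, and let $\K$ be an ultrapower of it which is saturated over small sets \cite[\S6.1]{CK}. Then $\K$ is a differential field of characteristic zero, and it is again an ultraproduct of the $K_p$, taken with repetitions \cite[\S6.5]{CK}. The maps $y\mapsto y^p$ and $\partial_i^p$ on the factors induce maps
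$$\Fr,\ \psi_1,\ldots,\psi_n:\ \K\longrightarrow\K\ .$$
The first is a field homomorphism whose values are constants. Each $\psi_i$ is a symmetry of $\K$. By \L o\'s's theorem, a first-order statement about these maps holds in $\K$ if it holds in $K_p$ for all large $p$. We use this without further comment.

\begin{lem}\label{lemkernel}
Suppose that $dy=\sum_l y_l\,du_l$ in $\K$, and that the vector field $D=\sum b_i\partial_i$ kills every $u_l$. Then $\psi=\sum\Fr(b_i)\psi_i$ satisfies $\psi y=\sum_l y_l\,\psi u_l$.
\end{lem}

\begin{proof}
We may work in $K_p$. The derivations $v$ such that $vy=\sum y_l\,vu_l$ form a $K_p$-vector space which contains the $\partial_i$. It also contains $D^p$, because $D$ kills $y$ and the $u_l$. By the formulae of Jacobson and Hochschild for the $p$-th power of a sum and of a multiple of derivations (see \cite[\S5]{Ka}), the difference $D^p-\sum b_i^p\partial_i^p$ is a vector field.
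\end{proof}

\subsection{Embeddings}
We need Tressl's structure theorem \cite{Tr}, which is a consequence of the theory of characteristic sets. Let $R\subset S$ be differential domains containing $\Z$, with $S$ differentially finitely generated over $R$. The theorem states that there are $R$-subalgebras $B,P\subset S$ and an element $0\neq h\in B$ such that:
\begin{enumerate}
\item $B_h$ is a finitely presented $R$-algebra, and $P$ is a polynomial ring over $R$ in a possibly infinite number of variables;
\item multiplication gives an isomorphism $B_h\otimes_RP\cong S_h$;
\item $S_h$ is finitely presented as a differential $R$-algebra.
\end{enumerate}

\begin{lem}\label{lemspread}
For $R\subset S$ as above, there is an element $0\neq a\in R$ with the following property. Every differential homomorphism from $R$ to a differential field $K$, of any characteristic, which does not kill $a$, extends to a differential homomorphism from $S$ to a differential field extension of $K$.
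\end{lem}

\begin{proof}
The generic fiber of $B_h$ over $R$ is an integral variety in characteristic zero. After replacing $h$ by a multiple, it is smooth. By finite presentation, there is an $a\neq0$ such that $\mathrm{Spec}\,B_h[1/a]\to\mathrm{Spec}\,R[1/a]$ is smooth and surjective. Then the differential ring $T=S_h\otimes_RK$ is non-zero and reduced, by (2).

Let $\mathfrak q$ be a minimal prime of $T$. If $y\in\mathfrak q$, then $sy=0$ for some $s\notin\mathfrak q$. Differentiating and multiplying by $s$ gives $s^2\partial_iy=0$, so $\partial_iy\in\mathfrak q$. Thus $\mathfrak q$ is a differential ideal, and the fraction field of $T/\mathfrak q$ is the required extension.
\end{proof}

\begin{lem}\label{lemembed}
Let $A\subset\K$ be a differential subfield and let $A'$ be a small differential field extension of $A$. Then $A'$ embeds in $\K$ over $A$.
\end{lem}

\begin{proof}
By saturation, it suffices to solve in $\K$ any finite system of differential equations and inequations over $A$ which has a solution in $A'$. Inequations can be turned into equations by adding unknowns. Let $R\subset A$ be the differential ring generated by the coefficients. By (3), after inverting one element we may assume that $R$ is finitely presented as a differential $\Z$-algebra. Let $S\subset A'$ be the differential $R$-algebra generated by a solution, and let $a$ be as in lemma \ref{lemspread}.

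Choose representatives in the factors of $\K$ for the generators of $R$. In almost all factors they satisfy the finitely many relations, and so define differential homomorphisms $R\to K_p$, almost none of which kill $a$. For these factors, the image of the system has a solution in an extension of $K_p$, and therefore in $K_p$. These solutions define a solution in $\K$.
\end{proof}

\subsection{Extension of symmetries}

\begin{prop}\label{propL}
Let $M$ be a small differential field of characteristic zero, and let $\delta_1,\ldots,\delta_m$ be symmetries of a differential subfield of $M$. There is an embedding of $M$ in $\K$, and a differential field $M\subset L\subset\K$ stable under $\Fr,\psi_1,\ldots,\psi_n$, such that every $\delta_j$ extends to a symmetry of $L$.
\end{prop}

\begin{proof}
Embed $M$ over $\Q$ by lemma \ref{lemembed}. Let $A\subset A'$ be small differential subfields of $\K$, and let $\delta:A\to\K$ be a derivation which commutes with the $\partial_i$ and kills the constants of $A$. We claim that $\delta$ extends to a map $A'\to\K$ with the same properties.

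By linear disjointness, we can first extend $\delta$ by zero on the constants of $A'$, and so assume that these lie in $A$. Let $B\subset\K$ be a small differential field containing $A'$ and $\delta(A)$. The $\partial_i$ act on the spaces of K\"ahler differentials
$$V=B\otimes_A\Omega^1_{A/\Q}\ \subset\ V'=B\otimes_{A'}\Omega^1_{A'/\Q}\ ,$$
where the map is injective because the characteristic is zero. The derivation $\delta$ defines a linear form $\lambda:V\to B$ which commutes with the $\partial_i$. Hence
$$B'=\mathrm{Sym}_B(V')\big/\big(\omega-\lambda(\omega):\omega\in V\big)$$
is a differential ring. It is a polynomial ring over $B$, so it is a domain. The universal derivation $A'\to V'\to B'$ extends $\delta$ and commutes with the $\partial_i$. Embedding the fraction field of $B'$ in $\K$ over $B$ proves the claim.

Now put $L_0=M$. Extend all the $\delta_j$ to $L_e$, and let $L_{e+1}$ be the differential field generated by $L_e$ and its images under $\Fr$, the $\psi_i$ and the $\delta_j$. Continue by induction, and take $L=\bigcup_eL_e$.
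\end{proof}

The extended symmetries commute with the $\partial_i$, but in general not with the $\psi_i$. This could not happen in any single field $K_p$, and it is the reason for passing to the ultraproduct.

\section{An obstruction to superposition}

\subsection{The chain rule}
Let $L\subset\K$ be a differential subfield which is stable under $\Fr$ and the $\psi_i$, and let $\Cc$ be its field of constants.

\begin{defn}\label{defalt}
Let $k\geq1$. A symmetry of $L$ is \emph{$(k+1)$-alternating} if it has the form
$$\Lambda=P(\psi_{i_0},\ldots,\psi_{i_k};\delta_1,\ldots,\delta_m)\ ,$$
where $i_0,\ldots,i_k$ are distinct, the $\delta_j$ are symmetries of $L$, and $P$ is a Lie polynomial which is multilinear and alternating in its first $k+1$ arguments.
\end{defn}

\begin{thm}\label{chain}
Let $\Lambda$ be $(k+1)$-alternating.

i) If $dy=\sum_{l=1}^kc_l\,du_l$ in $L$, then $\Lambda y=\sum_{l=1}^kc_l\,\Lambda u_l$.

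ii) Let $f$ be $k$-representable, with $U$ as in definition \ref{defrep}. If $L$ contains the differential field of meromorphic functions on $U$, then $\Lambda f=0$.
\end{thm}

\begin{proof}
i) Renumber so that $du_1,\ldots,du_s$ is a basis for the span of the $du_l$, and let $N$ be the field of \S\ref{sectsym}. It contains $y$ and all the $u_l$. Since $s\leq k$, there is a non-zero vector field $\sum_{j=0}^kb_j\partial_{i_j}$ which kills $u_1,\ldots,u_s$. By lemma \ref{lemkernel},
$$\sum_{j=0}^k\Fr(b_j)\,\widetilde\psi_{i_j}=0\qquad\hbox{on }N\ .$$
This is a non-trivial linear relation with coefficients in $\Cc$. As $P$ is alternating, lemma \ref{lemtilde} gives $\widetilde\Lambda=P(\widetilde\psi_{i_0},\ldots,\widetilde\psi_{i_k};\widetilde\delta_1,\ldots,\widetilde\delta_m)=0$. By $(\ref{tilde})$, this means that for $v\in N$ the element $\Lambda v$ is an $L$-linear function of $dv$, which is the assertion.

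ii) Every symmetry sends $x_i$ to a constant, so every commutator of symmetries kills $x_i$. Hence $\Lambda x_i=0$. We claim that
$$\sum_l\frac{\partial R_j}{\partial y_l}(x,y)\ \Lambda y_l=0\qquad\hbox{for all }j\ .$$
If $R_j$ is a polynomial, this holds because $\Lambda$ is a $\C$-linear derivation. If $R_j=v_0-g(v_1,\ldots,v_k)$, it follows from i) applied to $dv_0=\sum_l(\partial_lg)(v)\,dv_l$. The Jacobian matrix is invertible over $L$, so $\Lambda y_l=0$ for all $l$.
\end{proof}

\subsection{Linear differential systems}\label{sectlinear}
Let $Y$ be a fundamental matrix of an integrable linear system with coefficients in $\C(x)$, and suppose that $L$ contains $\C(x,Y)$. If a symmetry $\delta$ kills the $x_i$, then $\delta Y$ solves the same system, so
$$c(\delta)=Y^{-1}\,\delta Y$$
has entries in $\Cc$. Since $\delta\epsilon Y=Yc(\delta)c(\epsilon)$, the map $c$ is a homomorphism of Lie algebras.

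This applies to the $\psi_i$, and $c(\psi_i)$ is conjugate, up to sign, to the ultraproduct of the $p$-curvature matrices. It also applies to the elements of the Lie algebra of the differential Galois group \cite[Appendix D]{PS}. These are symmetries of $\C(x,Y)$, so by proposition \ref{propL} any finite number of them can be assumed to act on $L$. Theorem \ref{chain} thus becomes a condition on matrices.

\subsection{Example: the normal distribution}
Let $\xi=(\xi_1,\ldots,\xi_n)$ be a non-degenerate centered Gaussian vector. For $S\subset\{1,\ldots,n\}$, let $G_S$ and $\varphi_S$ be the distribution function and the density of $(\xi_i)_{i\in S}$. These are entire functions of $x$, and $G_\emptyset=\varphi_\emptyset=1$. For $j\notin S$, let $\lambda_{S,j}(x)$ be the linear form such that $\lambda_{S,j}(\xi)$ is the residual of the regression of $\xi_j$ on $(\xi_i)_{i\in S}$, divided by its standard deviation.

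We call $\xi$ \emph{general} if each $\lambda_{S,j}$ involves all the $x_i$ with $i\in S$, that is, if no partial correlation vanishes. The forms $\lambda_{S,j}$ are then pairwise non-proportional. Indeed, those with a given support $T$ are multiples of the rows of the inverse covariance matrix of $(\xi_i)_{i\in T}$. For $n=2$ the condition says that $\xi_1$ and $\xi_2$ are correlated.

\begin{thm}\label{gauss}
If $n\geq2$ and $\xi$ is general, then its distribution function $G_{\{1,\ldots,n\}}$ is not $(n-1)$-representable.
\end{thm}

\begin{proof}
Let $Y$ be the matrix with entries $Y_{S,T}=(\prod_{i\in S}\partial_i)\,G_T$. It is triangular, in the sense that $Y_{S,T}=0$ unless $S\subset T$. The quotient $Y_{S,T}/\varphi_S$ is a conditional distribution function, and depends only on the $\lambda_{S,j}$ for $j\notin S$. It follows that
$$dY_{S,T}=Y_{S,T}\,d\log\varphi_S+\sum_{j\notin S}Y_{S\cup j,T}\,\frac{d\lambda_{S,j}}{\partial_j\lambda_{S,j}}\ ,$$
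so $Y$ is a fundamental matrix of a system with polynomial coefficients. If $G$ is the standard normal distribution function, then
$$Y_{S,S}=\varphi_S\ ,\qquad Y_{S,S\cup j}=\varphi_S\,G(\lambda_{S,j})\ ,\qquad\varphi_{S\cup j}/\varphi_S\in\C^\times\exp(-\lambda_{S,j}^2/2)\ .$$

Let $K$ be the field generated by $\C(x)$ and the $\varphi_S$. No non-trivial $\C$-linear combination of the $G(\lambda_{S,j})$ lies in $K$. To see this, note that the differential Galois group of $K/\C(x)$ acts on the forms $dG(\lambda_{S,j})$ by pairwise distinct characters. If a combination of them were exact over $K$, then so would be one of them. This contradicts Liouville's theorem that $G$ is not elementary.

The Galois group of $K(Y)/K$ adds constants to the $G(\lambda_{S,j})$. By what we have just seen and the Galois correspondence, these constants are arbitrary. Put $S_j=\{1,\ldots,j\}$ and $\lambda_j=\lambda_{S_{j-1},j}$. Passing to the Lie algebra, we find symmetries $\delta_1,\ldots,\delta_n$ of $K(Y)$ which kill $K$, such that $\delta_j$ sends $G(\lambda_j)$ to $1$ and kills all the other $G(\lambda_{S,i})$.

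Suppose that $G_{S_n}$ is $(n-1)$-representable. Apply proposition \ref{propL} to these symmetries and the field of meromorphic functions on $U$. All the matrices $c(\delta)$ of \S\ref{sectlinear} are triangular. Write $\equiv$ for equality of all entries with $|T\setminus S|\leq1$. Then $c(\delta_j)\equiv E_j$, the elementary matrix in position $(S_{j-1},S_j)$.

In characteristic $p$, the equation $\partial\varphi=b\varphi$ implies $\partial^p\varphi=(b^p+\partial^{p-1}b)\varphi$. Since $\partial_i\log\varphi_S$ is linear, the diagonal entries of $c(\psi_i)$ are $\Fr(\partial_i\log\varphi_S)$. Hence
$$[c(\psi_i),c(\delta_j)]\equiv\Fr(\lambda_j\,\partial_i\lambda_j)\,E_j\ .$$
Consider the $n$-alternating symmetry
$$\Lambda=\sum_{\sigma\in\mathfrak S_n}\sgn(\sigma)\ \Big[[\psi_{\sigma(1)},\delta_1],\big[[\psi_{\sigma(2)},\delta_2],\ldots,[\psi_{\sigma(n)},\delta_n]\ldots\big]\Big]\ .$$
In a product of $n$ strictly triangular matrices, the entries with $|T\setminus S|\geq2$ make no contribution. Thus $c(\Lambda)$ is a multiple of $E_1\cdots E_n$, and
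$$\Lambda\,G_{S_n}=c(\Lambda)_{\emptyset,S_n}=\Fr\big(\lambda_1\cdots\lambda_n\det(\partial_i\lambda_j)\big)\ .$$
The matrix $(\partial_i\lambda_j)$ is triangular with non-zero diagonal, so this is not zero. This contradicts theorem \ref{chain}.
\end{proof}

\section{Unipotent functions on the configuration space}

\subsection{Notation}
From now on $r\geq2$ is fixed. Let $X$ be the space of $r+2$ distinct points $a_0,\ldots,a_{r+1}$ of $\E$ modulo translation. Here $a_0$ and $a_{r+1}$ are the endpoints $c$ and $z$ of $(\ref{introgamma})$. Setting $a_r=0$ identifies $X$ with the complement of the diagonals in $(\E\setminus0)^{r+1}$, which is a smooth affine variety. Our coordinates are the $a_j$ with $j\neq r$, and $\partial_j=\partial/\partial a_j$.

For $h\in H_1(\E)$, let $h_j\in H_1(X)$ be the class obtained by moving $a_j$ along $h$. The classes $h_j$ with $j\neq r$ identify $H_1(X)$ with $H_1(\E)^{r+1}$. Dually, the forms $da_j$ and $\wp(a_j)\,da_j$, for $j\neq r$, give a basis of $H^1(X,\C)$.

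\subsection{The length filtration}
Put $\Uu_\ell=0$ for $\ell<0$. For $\ell\geq0$, let $\Uu_\ell$ be the $\Oo(X)$-module generated by those holomorphic functions on the universal cover of $X$ whose partial derivatives all lie in $\Uu_{\ell-1}$. Thus $\Uu_0=\Oo(X)$, and $\Uu_1$ is generated by the primitives of closed regular one-forms. By induction, the $\Uu_\ell$ are increasing, stable under the $\partial_j$, and satisfy $\Uu_\ell\,\Uu_m\subset\Uu_{\ell+m}$. Their union $\Uu$ is a differential domain, on which $\pi=\pi_1(X)$ acts by analytic continuation.

Let $L$ be a differential field containing $\Uu$, with constants $\Cc$. By linear disjointness, $\Uu\otimes_\C\Cc$ is a subring of $L$.

\begin{lem}\label{lemlower}
Let $T:\Uu\to L$ be an $\Oo(X)$-linear map which commutes with the $\partial_j$ and vanishes on $\Uu_{m-1}$. Then $T(\Uu_\ell)\subset\Uu_{\ell-m}\otimes\Cc$ for all $\ell$.
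\end{lem}

\begin{proof}
Let $\ell\geq m$ and let $f$ be one of the generators of $\Uu_\ell$. By induction, the closed form $d(Tf)=T(df)$ has coefficients in $\Uu_{\ell-m-1}\otimes\Cc$. Its components along a basis of $\Cc$ over $\C$ are closed, and so have primitives in $\Uu_{\ell-m}$. Hence $Tf$ differs from an element of $\Uu_{\ell-m}\otimes\Cc$ by a constant.
\end{proof}

In particular, $\gamma-1$ lowers the filtration for every $\gamma\in\pi$. Therefore $\log\gamma$ is defined, and is a symmetry of the fraction field of $\Uu$. Let $\mathfrak t=\bigoplus_m\mathfrak t_m$ be the complex graded Lie algebra associated to the lower central series of $\pi$, so that $\mathfrak t_1=H_1(X,\C)$. It acts on $\gr\,\Uu$, the class of $\gamma$ in $\mathfrak t_m$ acting in degree $-m$ by $\gamma-1$.

A symmetry $\delta$ of $L$ which kills $\Oo(X)$ has a \emph{class} $[\delta]\in H_1(X,\Cc)$. It is defined by
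$$\delta\Big(\int\omega\Big)=\int_{[\delta]}\omega$$
for all closed regular one-forms $\omega$. The left-hand side is indeed a constant, and vanishes when $\omega$ is exact. Any extension of $\log\gamma$ to $L$ has class $[\gamma]$.

\begin{cor}\label{corgr}
Let $\delta_1,\ldots,\delta_m$ be symmetries of $L$ which kill $\Oo(X)$, and let $P$ be a homogeneous Lie polynomial of degree $w$. Then $P(\delta_1,\ldots,\delta_m)$ maps $\Uu_w$ to $\Uu_0\otimes\Cc$, and agrees on $\Uu_w$ with the action of $P([\delta_1],\ldots,[\delta_m])\in\mathfrak t_w\otimes\Cc$.
\end{cor}

\begin{proof}
By lemma \ref{lemlower}, each $\delta=\delta_j$ lowers the filtration on $\Uu\otimes\Cc$ by one. If $[\delta]=\sum c_i[\gamma_i]$, then $\delta-\sum c_i(\gamma_i-1)$ vanishes on $\Uu_1$, and so lowers the filtration by two. Thus $\delta$ acts on $\gr\,\Uu\otimes\Cc$ as $[\delta]$.
\end{proof}

\subsection{Elliptic polylogarithms}
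We use the following properties of $(\ref{kron})$, for which see \cite[\S3.4]{BL}.
\begin{enumerate}
\item[(K1)] $g^{(m)}$ is a polynomial of degree at most $m$ in $g^{(1)}$ with coefficients in $\Oo(\E\setminus0)$. The function $g^{(1)}$ has residue $1$ at every lattice point, and its derivative lies in $\Oo(\E\setminus0)$.
\item[(K2)] $F(t+\tau,\alpha)=e^{-2\pi i\alpha}F(t,\alpha)$.
\item[(K3)] $F(u,\alpha)F(v,\beta)=F(u,\alpha+\beta)F(v-u,\beta)+F(v,\alpha+\beta)F(u-v,\alpha)$.
\end{enumerate}
Multiply Fay's identity (K3) by $\alpha\beta(\alpha+\beta)$ and compare homogeneous parts. Since multiplication by $\alpha+\beta$ is injective, one finds that
\begin{equation}\label{fay}
g^{(m)}(u)\,g^{(m')}(v)\in\sum_{s+s'=m+m'}\Big(\Q\,g^{(s)}(u)\,g^{(s')}(v-u)+\Q\,g^{(s)}(v)\,g^{(s')}(u-v)\Big)\ .
\end{equation}

A \emph{letter} is a pair $(m,j)$ with $m\geq0$ and $1\leq j\leq r$. Its \emph{weight} is $m+1$. We only consider words $v=(m_1,j_1)\ldots(m_e,j_e)$ in which $j_1,\ldots,j_e$ are distinct. For such a word, put $b_l=a_{j_l}$ and $g_l(t)=g^{(m_l)}(t-b_l)$, and let
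$$\Gamma_v=[g_1|\ldots|g_e]=\int_{a_0<t_1<\ldots<t_e<a_{r+1}}g_1(t_1)\cdots g_e(t_e)\,dt_1\cdots dt_e\ .$$
The integral is taken along a path in $\C$ which avoids the translates of the $a_j$, for $1\leq j\leq r$. This path is arbitrary, and its choice fixes a branch. For the empty word we set $\Gamma_v=1$.

\begin{lem}\label{lemweight}
If $v$ has weight $w$, then $\Gamma_v\in\Uu_w$.
\end{lem}

\begin{proof}
Integration by parts gives the differential equation (compare \cite{BL,BDDPT})
\begin{eqnarray*}
d\Gamma_v&=&g_1(a_0)\,[g_2|\ldots|g_e]\,d(b_1-a_0)+g_e(a_{r+1})\,[g_1|\ldots|g_{e-1}]\,d(a_{r+1}-b_e)\\
&&+\ \sum_{l=1}^{e-1}\ [g_1|\ldots|g_lg_{l+1}|\ldots|g_e]\,d(b_{l+1}-b_l)\ .
\end{eqnarray*}
By $(\ref{fay})$, every coefficient is a linear combination of products $g^{(s)}(a_i-a_j)\,\Gamma_{v'}$, where $i\neq j$ and $v'$ has $e-1$ letters and weight $w-1-s$. By (K1), $g^{(s)}(a_i-a_j)$ lies in $\Uu_s$. The lemma follows by induction on $e$.
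\end{proof}

\begin{lem}\label{lemupper}
If $v$ has $e\geq1$ letters, then $\Gamma_v$ is locally a polynomial in holomorphic functions of at most $e$ differences $a_i-a_j$.
\end{lem}

\begin{proof}
Deform the path so that it passes through $b_e+c'$, for a suitable constant $c'$, and apply the formula for the composition of paths. By translation invariance, each factor depends only on $b_1-b_e,\ldots,b_{e-1}-b_e$ and on one of $a_0-b_e$, $a_{r+1}-b_e$.
\end{proof}

\subsection{The $p$-curvature of $\E$}
The following fact is classical ($A$ is the Hasse invariant). We include a proof.

\begin{lem}\label{lemhasse}
Let $y^2=f(x)=4x^3-g_2x-g_3$ be an elliptic curve over a field of characteristic $p\geq5$, and let $\partial=y\,d/dx$. Then $\partial^{p-1}x=Ax+B$, where $A,B$ are elements of the ground field which are not both zero.
\end{lem}

\begin{proof}
We have $\partial^{2j}x=Q_j(x)$, where $Q_0=x$ and $Q_{j+1}=fQ_j''+\frac12f'Q_j'$. By induction, $Q_j=(2j+1)!\,x^{j+1}+$ lower terms. Let $Q=Q_{(p-1)/2}$. The derivation $\partial^p$ of the function field equals $Q'(x)\,\partial$. It commutes with $\partial$, so $Q''=0$. As $\deg Q<p$, we get $Q=Ax+B$.

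Let $R=Q'_{(p-3)/2}$. Then $fR^2$ has degree exactly $p$, and its derivative is $2RQ$. If $Q$ were zero, then $fR^2$ would have only one root in an algebraic closure. This is impossible, since $f$ has three.
\end{proof}

\begin{prop}\label{propclass}
Let $L\subset\K$ be a differential field which contains $\Uu$ and is stable under the $\psi_j$. There are $A\in\Cc$ and $0\neq h\in H_1(\E,\Cc)$ such that, for all $j\neq r$, the symmetry $\psi_j-A\partial_j$ kills $\Oo(X)$ and has class $h_j$.
\end{prop}

\begin{proof}
Lemma \ref{lemhasse} is a statement about the polynomial $Q$, which depends only on $p,g_2,g_3$. Applying it in the factors of $\K$, we obtain constants $A,B$, not both zero and independent of $j$, such that
$$\psi_j\Big(\int\wp(a_j)\,da_j\Big)=A\,\wp(a_j)+B\ .$$
Differentiating shows that $\psi_j=A\partial_j$ on $\wp(a_j)$ and $\wp'(a_j)$. In particular $A,B\in L$. Both $\psi_j$ and $\partial_j$ kill functions of the other coordinates, so $\psi_j-A\partial_j$ kills the function field of $X$. It sends $a_j$ to $-A$ and $\int\wp(a_j)\,da_j$ to $B$. Thus we can define $h$ by $\int_hdt=-A$ and $\int_h\wp(t)\,dt=B$.
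\end{proof}

\section{A computation with elliptic braids}

\subsection{Reminders on the Lie algebra $\mathfrak t$}
Let $\langle\ ,\ \rangle$ be the intersection form on $H_1(\E)$. With a suitable choice of sign, the classes $t_{ij}=t_{ji}\in\mathfrak t_2$ of small loops around the divisors $a_i=a_j$ satisfy the following relations (\cite{Bez}, \cite[\S1.1 and \S2]{CEE}). The indices $i,j,l,m\in\{0,\ldots,r+1\}$ are distinct, and $h,h'\in H_1(\E)$ are arbitrary.
\begin{eqnarray}
&&[h_i,h'_j]=\langle h,h'\rangle\,t_{ij}\ ,\qquad[h_i,h'_i]=-\langle h,h'\rangle\textstyle\sum_{j\neq i}t_{ij}\ ,\label{rel1}\\
&&[h_l,t_{ij}]=0\ ,\qquad[h_i+h_j,t_{ij}]=0\ ,\label{rel2}\\
&&[t_{ij},t_{lm}]=0\ ,\qquad[t_{ij},t_{il}+t_{jl}]=0\ .\label{rel3}
\end{eqnarray}
We extend scalars to a field $\Cc\supset\C$. For elements of a Lie algebra, we abbreviate
$$\{z_1,\ldots,z_i\}=[z_i,[z_{i-1},\ldots,[z_2,z_1]\ldots]]\ .$$

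\subsection{An alternating sum}
Let $J=\{1,\ldots,r-1,r+1\}$. The sign of a bijection $\sigma:\{1,\ldots,r\}\to J$ is taken with respect to the natural orders.

\begin{prop}\label{propbraid}
If $\langle h,h'\rangle=1$, then
\begin{equation}\label{altsum}
\sum_\sigma\sgn(\sigma)\ \big\{[h_{\sigma(1)},h'_1],\ldots,[h_{\sigma(r)},h'_r]\big\}=\pm\,\{t_{1,r+1},\ldots,t_{r,r+1}\}\ .
\end{equation}
\end{prop}

\begin{proof}
Tensor with the exterior algebra on generators $e_j$, $j\in J$, and extend the bracket by $[\omega\otimes z,\omega'\otimes z']=\omega\wedge\omega'\otimes[z,z']$. Put $e_0=e_r=0$. By $(\ref{rel1})$,
$$Z_i:=\sum_{j\in J}e_j\otimes[h_j,h'_i]=\sum_{j\neq i}(e_j-e_i)\otimes t_{ij}\ .$$
Up to sign, the left-hand side of $(\ref{altsum})$ is the coefficient of $\bigwedge_{j\in J}e_j$ in $\{Z_1,\ldots,Z_r\}$. We claim that, for $1\leq i\leq r$,
\begin{equation}\label{path}
\{Z_1,\ldots,Z_i\}=\sum_{m\notin\{1,\ldots,i\}}\varepsilon_{i,m}\otimes T_{i,m}\ ,
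\end{equation}
where
$$\varepsilon_{i,m}=(e_m-e_i)\wedge(e_i-e_{i-1})\wedge\ldots\wedge(e_2-e_1)\ ,\qquad T_{i,m}=\{t_{12},t_{23},\ldots,t_{i-1,i},t_{im}\}\ .$$

This is clear for $i=1$. Assume it for some $i<r$. The bracket of $Z_{i+1}$ with the term indexed by $m$ is
\begin{equation}\label{step}
\sum_{j\neq i+1}(e_j-e_{i+1})\wedge\varepsilon_{i,m}\otimes[t_{i+1,j},T_{i,m}]\ .
\end{equation}
Let $S=\{1,\ldots,i,m\}$. The element $T_{i,m}$ only involves indices in $S$, and $(e_j-e_l)\wedge\varepsilon_{i,m}=0$ for all $j,l\in S$. If $m=i+1$, the terms of $(\ref{step})$ with $j\in S$ vanish, and the others give the right-hand side of $(\ref{path})$ for $i+1$. If $m\neq i+1$, the terms with $j\notin S$ vanish by $(\ref{rel3})$. The remaining terms all have the same exterior factor, and $\sum_{j\in S}t_{i+1,j}$ commutes with $T_{i,m}$ by $(\ref{rel3})$, so $(\ref{step})$ is zero. This proves $(\ref{path})$.

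Since $e_0=e_r=0$, we have $\varepsilon_{r,0}=0$ and $\varepsilon_{r,r+1}=\pm\bigwedge_{j\in J}e_j$. The left-hand side of $(\ref{altsum})$ is therefore $\pm T_{r,r+1}$. It remains to show that
$$T_{i,m}=(-1)^{i-1}\{t_{1m},\ldots,t_{im}\}\ .$$
This is trivial for $i=1$. For $i\geq2$, the elements $t_{ji}$ and $t_{lm}$ commute when $j,l\in\{1,\ldots,i-1\}$ are distinct. Hence the mixed terms vanish on expanding, and
$$\{t_{1i}+t_{1m},\ldots,t_{i-1,i}+t_{i-1,m}\}=\{t_{1i},\ldots,t_{i-1,i}\}+\{t_{1m},\ldots,t_{i-1,m}\}\ .$$
The left-hand side commutes with $t_{im}$ by $(\ref{rel3})$. As $T_{i,m}=[t_{im},T_{i-1,i}]$, the formula follows by induction.
\end{proof}

\begin{example}
For $r=2$ we have $J=\{1,3\}$, and $(\ref{altsum})$ reads
$$\big[[h_3,h'_2],[h_1,h'_1]\big]-\big[[h_1,h'_2],[h_3,h'_1]\big]=-[t_{23},t_{01}+t_{12}+t_{13}]-[t_{12},t_{13}]=[t_{23},t_{13}]\ .$$
\end{example}

Let $\beta\in H_1(\E)$ be the class of the period $\tau$, and let $n_1,\ldots,n_r\geq1$. Define
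\begin{equation}\label{Theta}
\Theta=\big\{\ad(\beta_{r+1})^{n_1-1}t_{1,r+1}\ ,\ \ldots\ ,\ \ad(\beta_{r+1})^{n_r-1}t_{r,r+1}\big\}\ \in\ \mathfrak t_w\ ,
\end{equation}
where $w=\sum_j(n_j+1)$.

\begin{cor}\label{corbraid}
The operator $\prod_{j=1}^r\ad(\beta_j)^{n_j-1}$ sends the left-hand side of $(\ref{altsum})$ to $\pm\Theta$.
\end{cor}

\begin{proof}
By $(\ref{rel1})$ and $(\ref{rel2})$, the derivation $\ad(\beta_j)$ kills $\beta_{r+1}$, kills $t_{l,r+1}$ for $l\neq j$, and sends $t_{j,r+1}$ to $-[\beta_{r+1},t_{j,r+1}]$.
\end{proof}

\section{Elliptic polylogarithms and superpositions}

\subsection{Monodromy in the last variable}
Let $\Gamma=\Gamma_{n_1,\ldots,n_r}(a_0;a_1,\ldots,a_r;a_{r+1})$. It corresponds to the word $v_0=(n_1,1)\ldots(n_r,r)$, so $\Gamma\in\Uu_w$ by lemma \ref{lemweight}.

\begin{lem}\label{lemmono}
For every branch of $\Gamma$, we have $\Theta\,\Gamma=\pm(2\pi i)^{n_1+\ldots+n_r}$.
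\end{lem}

\begin{proof}
Let $\gamma$ be a loop of the point $a_{r+1}$ in the class $\beta$, and let $\rho_j$ be a small loop of $a_{r+1}$ around $a_j$. Up to sign, $\Theta$ acts on $\Uu_w$ by the expression $(\ref{Theta})$, with $\gamma-1$ in place of $\beta_{r+1}$ and $\rho_j-1$ in place of $t_{j,r+1}$. We can therefore hold $a_0,\ldots,a_r$ fixed. Let $V_\ell$ be the $\C$-span of the functions $\Gamma_v$ of $a_{r+1}$, for $v$ of weight at most $\ell$.

Define the following linear operators on words, and extend $v\mapsto\Gamma_v$ by linearity. The operator $S_{m,j}$ deletes the first letter if it is $(m,j)$, and gives zero otherwise. Let $S_0=\sum_jS_{0,j}$. Let $D$ be the derivation, for concatenation, which sends $(m,j)$ to $(m-1,j)$ if $m\geq1$ and kills $(0,j)$. Then $[S_{m,j},D]=S_{m+1,j}$.

If $v$ has weight $\ell$, we have
\begin{eqnarray}
(\gamma-1)\,\Gamma_v&\equiv&-2\pi i\,\Gamma_{Dv}+\tau\,\Gamma_{S_0v}\pmod{V_{\ell-2}}\ ,\label{mono1}\\
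(\rho_j-1)\,\Gamma_v&\equiv&2\pi i\,\Gamma_{S_{1,j}v}\pmod{V_{\ell-3}}\ .\label{mono2}
\end{eqnarray}
Indeed, continuation along $\gamma$ replaces the path of integration by a fixed path from $a_0$ to $a_0+\tau$, followed by the translate of the original path by $\tau$. The formula for the composition of paths, together with (K2), gives $(\ref{mono1})$. Continuation along $\rho_j$ inserts, at the start of the path, a closed loop in $\C$ around one translate of $a_j$. By (K1), the only non-empty word of weight at most two with a non-zero integral along this loop is $(1,j)$, and its integral is $2\pi i$. This gives $(\ref{mono2})$.

Since $\Theta$ has degree $w$ and $V_{-1}=0$, the error terms in $(\ref{mono1})$ and $(\ref{mono2})$ do not contribute to $\Theta\,\Gamma$. Nor does $S_0$, because any monomial containing it deletes more than $r$ letters. What remains is $\pm(2\pi i)^{n_1+\ldots+n_r}$ times the image of
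$$\{S_{n_1,1},\ldots,S_{n_r,r}\}\,v_0=S_{n_r,r}\cdots S_{n_1,1}\,v_0\ ,$$
which is the empty word.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\E$ be a complex elliptic curve, let $r\geq2$, and let $n_1,\ldots,n_r\geq1$. Every branch of the function
$$\Gamma_{n_1,\ldots,n_r}(a_0;a_1,\ldots,a_{r-1},0;a_{r+1})$$
is $r$-representable, and no branch is $(r-1)$-representable.
\end{thm}

\begin{proof}
The first assertion is lemma \ref{lemupper}. Suppose that a branch $\Gamma$ is $(r-1)$-representable, and let $U$ be as in definition \ref{defrep}. After shrinking $U$, we can view it as an open subset of the universal cover of $X$, so that $\Uu$ lies in the field $M$ of meromorphic functions on $U$. Apply proposition \ref{propL} to $M$ and to the symmetries $\log\gamma$, where $\gamma$ runs over a finite set of generators of $\pi$. We obtain a field $L$ with constants $\Cc$. Taking linear combinations, we see that every element of $H_1(X,\Cc)$ is the class of a symmetry of $L$ which kills $\Oo(X)$.

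Let $A$ and $h$ be as in proposition \ref{propclass}. As $h\neq0$, there is an $h'\in H_1(\E,\Cc)$ with $\langle h,h'\rangle=1$. For $1\leq j\leq r$, choose symmetries $\delta_j$ and $\epsilon_j$ with classes $h'_j$ and $\beta_j$, and put
$$\Lambda=\prod_{j=1}^r\ad(\epsilon_j)^{n_j-1}\ \sum_\sigma\sgn(\sigma)\ \big\{[\psi_{\sigma(1)},\delta_1],\ldots,[\psi_{\sigma(r)},\delta_r]\big\}\ ,$$
where $\sigma$ runs over the bijections $\{1,\ldots,r\}\to J$. This symmetry is $r$-alternating, so $\Lambda\Gamma=0$ by theorem \ref{chain}.

On the other hand, $\Lambda$ does not change if we replace each $\psi_j$ by $\psi_j-A\partial_j$, since $A\partial_j$ is central. It is then a homogeneous Lie polynomial of degree $w$ in symmetries which kill $\Oo(X)$. By corollaries \ref{corgr} and \ref{corbraid} and lemma \ref{lemmono},
$$\Lambda\Gamma=\pm\,\Theta\,\Gamma=\pm(2\pi i)^{n_1+\ldots+n_r}\neq0\ .$$
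This is a contradiction.
\end{proof}

\begin{cor}\label{maincor}
For any constant $c\notin\Z+\tau\Z$, no branch of the function of $r$ variables
$$f(a_1,\ldots,a_{r-1},z)=\Gamma_{n_1,\ldots,n_r}(c;a_1,\ldots,a_{r-1},0;z)$$
is $(r-1)$-representable.
\end{cor}

\begin{proof}
Suppose that $f$ is given by a system $(\ref{system})$ with $k=r-1$ on $U'\times\Delta$, where $\Delta$ is a small disc. Let $a_0,a_{r+1}\in\Delta$, and take the branch of $\Gamma$ defined by a path inside $\Delta$. By composition of paths,
$$\Gamma-f(a_1,\ldots,a_{r-1},a_{r+1})+f(a_1,\ldots,a_{r-1},a_0)$$
is a polynomial in iterated integrals with at most $r-1$ letters. By lemma \ref{lemupper}, these are locally polynomials in functions of $r-1$ differences. Hence $\Gamma$ is $(r-1)$-representable, contrary to theorem \ref{main}.
\end{proof}

By lemma \ref{lemupper} again, it follows that $(\ref{introgamma})$ is not an algebraic function of multiple polylogarithms and multiple elliptic polylogarithms of depth less than $r$. The latter may be attached to any fixed elliptic curves, and the arguments may be any superpositions of functions of $r-1$ variables, such as algebraic functions of the $\wp(a_j)$ and their elliptic logarithms.

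\subsection{Generalizations}
The proof of theorem \ref{chain} uses nothing about the functions $g$ in definition \ref{defrep} except the identity $dv_0=\sum_l(\partial_lg)(v)\,dv_l$. It therefore applies equally when $x$ ranges over an open subset of a translate of $\R^n$, the $y_l$ and $g$ are real $C^\infty$ functions, and the real and imaginary parts of $f$ are among the $y_l$. One takes Taylor series at a point where the Jacobian does not vanish, and uses the fraction field of the ring of formal power series for $M$. Thus theorems \ref{gauss} and \ref{main} also exclude superpositions of smooth functions. We do not know whether the vanishing of all $(k+1)$-alternating symmetries on an iterated integral is sufficient for it to be $k$-representable.

\end{document}
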